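\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{defi}{Definition}[subsection]
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}
\newtheorem*{theointro}{Theorem}
\newtheorem{theosec}{Theorem}[section]
\newtheorem{propsec}[theosec]{Proposition}

\newcommand{\rem}{\paragraph{Remark :}}
\newcommand{\nota}{\paragraph{Notation :}}
\newcommand{\voc}{\paragraph{Vocabulary :}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\gro}[3]{\left\langle #1,#2\right\rangle_{#3}}
\newcommand{\freeprod}{\mathop{\mbox{\Large$\ast$}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title{Asphericity and hyperbolicity for rotation families:\\ the optimal small cancellation constants}
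\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the classical thresholds of small cancellation theory are valid for rotation families. A $C(6)$ condition gives the Cohen--Lyndon property and asphericity for contracting subsets of any geodesic space. Over a hyperbolic space, a $C(7)$ condition gives hyperbolicity. In particular the unspecified constant in Coulon's very small cancellation theorem can be any number less than $1/6$, and this is optimal.
\end{abstract}

\tableofcontents

\section*{Introduction}

\paragraph{}
This article determines how much small cancellation is needed to keep a space aspherical when cones are attached to it. If the space is a graph, the answer is classical: the $C(6)$ condition gives asphericity \cite{Lyn66}, and the $C(7)$ condition gives hyperbolicity. For spaces of higher dimension with hyperbolic universal cover, R.~Coulon obtained both conclusions in \cite{Cou11} under a \emph{very small} cancellation condition, whose constants come from an ultra-limit argument. We prove that the thresholds are in fact the same as for graphs.

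\paragraph{}
Here is a typical case. Let $M=X/G$ be a closed manifold of curvature at most $-1$, with universal cover $X$, and put $\delta=\ln 3$. Let $Y$ be a complete totally geodesic submanifold of $X$ whose stabilizer $H$ acts co-compactly on it. One may think of the real hyperbolic space inside the complex one. Let $\rho$ be the systole of $Y/H$, and let $\Delta$ be the largest diameter of an intersection of the $20\delta$-neighbourhoods of two distinct translates of $Y$.

\begin{theointro}[cf. Th. \ref{manifolds}]
If $\rho\geq 5\Delta+10^6\delta$, then the space obtained by attaching to $M$ a cone over $Y/H$ is aspherical. If $\rho\geq 6\Delta+10^6\delta$, then its fundamental group is moreover hyperbolic.
\end{theointro}

\paragraph{}
The general framework is that of M.~Gromov's rotation families \cite{Gro01,Gro03}. A group $G$ acts on a geodesic space $X$ and permutes pairs $(Y_i,H_i)_{i\in I}$, where $Y_i\subset X$ and $H_i$ is a subgroup preserving $Y_i$. Let $N$ be the subgroup generated by the $H_i$ and $\bar G=G/N$. Let $\dot X$ be the space $X$ with a cone attached along each $Y_i$, and $\bar X=\dot X/N$. We write $\rho_i$ for the least displacement of a non-trivial element of $H_i$, and $\Delta_i$ for the largest overlap of $Y_i$ with another member of the family.

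\begin{theointro}[cf. Cor. \ref{metric theorem} and Prop. \ref{optimal}]
Let $\delta>0$. Assume that $X$ is $\delta$-hyperbolic and that the $Y_i$ are $10\delta$-quasi-convex.
\begin{enumerate}
\item If $\rho_i\geq 5\Delta_i+10^6\delta$ for all $i$, and if $X$ and the $Y_i$ are weakly contractible, then so is $\bar X$.
\item If $\rho_i\geq 6\Delta_i+10^6\delta$ for all $i$, then $\bar X$ is hyperbolic. If in addition $G$ acts properly and co-compactly on $X$, each $H_i$ acts co-compactly on $Y_i$ and $I/G$ is finite, then $\bar G$ is hyperbolic.
\end{enumerate}
Neither $5$ nor $6$ can be lowered, whatever the coefficient of $\delta$.
\end{theointro}

Put $\rho=\inf\rho_i$ and $\Delta=\sup\Delta_i$. The main theorem of \cite{Cou11} asserts that \emph{there exist} $\delta_0,\Delta_0>0$ such that $\bar X$ is hyperbolic when $\delta/\rho\leq\delta_0$ and $\Delta/\rho\leq\Delta_0$. By the result above, every $\Delta_0<1/6$ is admissible, with $\delta_0=10^{-6}(1-6\Delta_0)$. The value $\Delta_0=1/6$ is not. For asphericity the critical value is $1/5$. Moreover each $Y_i$ is only compared with its own overlaps, which need not be bounded over the family. The asphericity theorem of \cite{Cou11} also requires a bound on the dimension and a metric control on the contraction of balls; both are removed here.

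\paragraph{}
We deduce this from two non-metric statements. An $\epsilon$-piece of $Y_i$ is a ball of radius $\epsilon$, or the intersection of the $\epsilon$-neighbourhoods of $Y_i$ and of another $Y_j$. The condition $C(\ell,\epsilon)$ says that at least $\ell$ pieces are needed to join a point of $Y_i$ to its image under a non-trivial element of $H_i$. In the first statement $X$ need not be hyperbolic. We only ask the $Y_i$ to be contracting (Def.~\ref{contracting}).

\begin{theointro}[cf. Th. \ref{C6 theorem}]
Let $X$ be any geodesic space. Assume that the $Y_i$ are $\theta$-contracting and that $C(6,1000\,\theta)$ holds. Then $N$ is the free product of the $H_i$ over a suitable set of representatives of $I/N$. If $X$ and the $Y_i$ are weakly contractible, then so is $\bar X$.
\end{theointro}

\begin{theointro}[cf. Th. \ref{C7 theorem}]
Assume that $X$ is $\delta$-hyperbolic, that the $Y_i$ are $10\delta$-quasi-convex and that $C(7,5\cdot10^4\delta)$ holds. Then $\bar X$ is hyperbolic.
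\end{theointro}

\paragraph{}
The decomposition of $N$ as a free product is called the Cohen--Lyndon property, after \cite{CohLyn63}. The closest earlier results are of two kinds.

Those of the first kind have the classical constants, but $X$ is a tree. D.~Gruber proved asphericity and hyperbolicity for graphical $C(6)$ and $C(7)$ presentations \cite{Gru15}; see \cite{GruSis18} for the coned-off space, and \cite{Gro01,Mar} for metric conditions over trees. M.~Arenas proved the Cohen--Lyndon property for $C(6)$ presentations \cite{Are23}. She also treated cubical presentations under a $C(9)$ condition \cite{Are24}. In that theory hyperplanes produce additional pieces, and we do not recover her cubical result.

Those of the second kind allow general spaces, but require very small cancellation or sufficiently deep subgroups. They include the theorem of T.~Delzant and M.~Gromov \cite{DelGro08} and its descendants \cite{Cou11,Cou14}, the free product theorems for very rotating and spinning families \cite{DGO17,CMM21,BDDKPS}, and the Cohen--Lyndon and asphericity theorems for Dehn fillings \cite{Sun20,PetSun}. Cyclic relators in hyperbolic groups had been studied before, under metric conditions, in \cite{Ols93,Cha94,Del96}. To our knowledge, the classical thresholds were not known for general rotation families on hyperbolic spaces, even in metric form.

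\paragraph{}
The proof uses neither van Kampen diagrams nor the Cartan--Hadamard theorem. We exhaust $I$ by \emph{windmills}, following F.~Dahmani, V.~Guirardel and D.~Osin \cite{DGO17}, who built on an idea of Gromov. As in \cite{CMM21,BDDKPS}, each step is a ping-pong argument based on Behrstock's inequality. What gives the optimal constants is the invariant carried along the induction: the projection of a windmill on a set $Y_i$ outside it can be crossed with \emph{two} pieces. This imitates the convexity of balls in systolic complexes \cite{JanSwi06}, whose link with the $C(6)$ condition is due to D.~Wise (see \cite{OsaPry18}). A related exhaustion of $C(6)$ complexes is used in \cite{Are23}. The difficulty is to keep the coarse errors from accumulating.

\paragraph{}
Section~\ref{sec contracting} collects facts about projections. Section~\ref{sec families} translates the small cancellation condition into a bound on angles. Section~\ref{sec windmills} contains the induction, and shows that under $C(7)$ geodesic bigons are thin in the quotient. The main theorems are proved in Section~\ref{sec main}. Section~\ref{sec examples} deals with manifolds and with optimality.

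\rem The very small cancellation theorems also describe $\bar X$ on balls that are large compared to its hyperbolicity constant. This matters for iterated constructions, and we make no claim about it.

\paragraph{Question :} Is there a similar theory for the conditions $C(4)$--$T(4)$ and $C(3)$--$T(6)$?

\section{Contracting subsets}
\label{sec contracting}

Throughout, $X$ is a geodesic metric space. We write $|x-x'|$ for the distance between two points and $[x,x']$ for a geodesic joining them. For subsets $Y$ and $Z$, the number $d(Y,Z)$ is the infimum of the distances between their points, and $Y^{+r}=\{x : d(x,Y)\leq r\}$. ``Within $r$'' means at distance at most $r$. A subset $Y$ is $\alpha$-quasi-convex if all geodesics with endpoints in $Y$ lie in $Y^{+\alpha}$.

\subsection{Projections}

\begin{defi}
\label{contracting}
Fix $\theta>0$ and let $Y$ be a non-empty subset of $X$. A \emph{projection} of $x$ on $Y$ is a point $p\in Y$ with $|x-p|\leq d(x,Y)+\theta/10$. The set $Y$ is \emph{$\theta$-contracting} if, whenever $p,p'$ are projections of $x,x'$ on $Y$ with $|p-p'|>\theta$, every geodesic $[x,x']$ passes within $\theta$ of $p$ and within $\theta$ of $p'$.
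\end{defi}

This is one of the usual forms of strong contraction (compare \cite{ACT15}). A single point is $\theta$-contracting. Until the end of Section~\ref{sec contracting} we rescale $X$ so that $\theta=1$.

\nota The set of all projections on $Y$ of all points of $Z$ is denoted by $\pi_Y(Z)$.

\paragraph{}
The next lemma is standard; we prove it in order to fix the constants. Its last item is Behrstock's inequality \cite{Beh06}.

\begin{lemm}
\label{projections}
Let $Y$ and $Z$ be $1$-contracting. Let $p,p'$ be projections of $x,x'$ on $Y$.
\begin{enumerate}
\item $|p-p'|\leq|x-x'|+2$.
\item For all $y\in Y$ we have $|x-y|\geq|x-p|+|p-y|-2$.
\item $Y$ is $2$-quasi-convex.
\item If $\diam\pi_Y(Z)>2$, then $\pi_Y(Z)\subset Z^{+3}$.
\item Let $q$ be a projection of $x$ on $Z$. Let $p_1$ be a projection of $q$ on $Y$ and $q_1$ a projection of $p$ on $Z$. Then $|p-p_1|\leq4$ or $|q-q_1|\leq4$. In particular $d(p,\pi_Y(Z))\leq4$ or $d(q,\pi_Z(Y))\leq4$.
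\end{enumerate}
\end{lemm}

\begin{proof}
Item (i) follows from the definition. A point $y\in Y$ is a projection of itself. Hence $[x,y]$ passes within $1$ of $p$, whether or not $|p-y|>1$. This gives (ii). If $x$ lies on a geodesic $[y,y']$ with $y,y'\in Y$, then (ii) gives
\[
|y-y'|=|x-y|+|x-y'|\geq2|x-p|+|y-y'|-4,
\]
which proves (iii).

Under the assumption of (iv), each point of $\pi_Y(Z)$ is at distance more than $1$ from another one. It is thus within $1$ of a geodesic with endpoints in $Z$, and (iii) applies to $Z$.

Suppose that both distances in (v) exceed $4$. Then $[x,q]$ passes within $1$ of $p$, so $|x-q|\geq|x-p|+|p-q|-2$. Adding the symmetric inequality gives $|p-q|\leq2$. By (i) we get $|p-p_1|\leq4$, a contradiction.
\end{proof}

\subsection{Quasi-convex subsets of hyperbolic spaces}

We use the conventions of \cite{Cou11}. Put $\gro yzx=\frac12(|x-y|+|x-z|-|y-z|)$. The space $X$ is $\delta$-hyperbolic if $\gro xzt\geq\min\{\gro xyt,\gro yzt\}-\delta$ for all $x,y,z,t$. In that case each side of a geodesic quadrilateral lies in the $8\delta$-neighbourhood of the three others, and $d(x,[y,z])\leq\gro yzx+4\delta$ (see \cite[Chap.~1 and 3]{CDP90}).

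\begin{lemm}
\label{hyperbolic projections}
Assume that $X$ is $\delta$-hyperbolic with $\delta=1/50$. Let $Z$ be $\alpha$-quasi-convex and let $p,p'$ be projections of $x,x'$ on $Z$.
\begin{enumerate}
\item For all $z\in Z$ we have $|x-z|\geq|x-p|+|p-z|-2\alpha-1$.
\item If $|p-p'|>2\alpha+\frac12$, then every geodesic $[x,x']$ passes within $\alpha+\frac12$ of $p$ and of $p'$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $c=\alpha+4\delta+\frac1{10}$. For $z\in Z$ we have $d(x,Z)\leq\gro pzx+4\delta+\alpha$. Hence $\gro xzp=|x-p|-\gro pzx\leq c$, which gives (i). In the situation of (ii),
\[
\gro{x'}{p'}p=|p-p'|-\gro{x'}p{p'}>c+\delta,
\]
whereas $\min\{\gro x{x'}p,\gro{x'}{p'}p\}\leq\gro x{p'}p+\delta\leq c+\delta$. Therefore $\gro x{x'}p\leq c+\delta$ and $d(p,[x,x'])\leq c+5\delta\leq\alpha+\frac12$. The same holds for $p'$.
\end{proof}

Taking $\alpha=10\delta=1/5$ and rescaling, we obtain the following.

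\begin{coro}
\label{qc contracting}
Let $\delta>0$. A $10\delta$-quasi-convex subset of a geodesic $\delta$-hyperbolic space is $50\delta$-contracting.
\end{coro}

\section{Rotation families}
\label{sec families}

\subsection{The small cancellation condition}

\begin{defi}[Rotation family]
Let $G$ be a group acting by isometries on $X$, and acting on a set $I$. Write $G_i$ for the stabilizer of $i\in I$. A \emph{rotation family} $(Y_i,H_i)_{i\in I}$ consists of non-empty subsets $Y_i\subset X$ and subgroups $H_i\subset G_i$ such that $Y_{gi}=gY_i$ and $H_{gi}=gH_ig^{-1}$ for all $g\in G$ and $i\in I$.
\end{defi}

Unlike \cite{Cou11}, we do not require $H_i$ to have finite index in $G_i$. The $H_i$ generate a normal subgroup $N$ of $G$, and we put $\bar G=G/N$.

\begin{defi}[Condition $C(\ell,\epsilon)$]
An \emph{$\epsilon$-piece} of $Y_i$ is a closed ball of radius $\epsilon$ in $X$, or a set $Y_i^{+\epsilon}\cap Y_j^{+\epsilon}$ with $j\neq i$. A \emph{chain} from $y$ to $y'$ is a sequence of sets $P_1,\dots,P_m$ with $y\in P_1$, $y'\in P_m$ and $P_r\cap P_{r+1}\neq\emptyset$ for $r<m$. The family satisfies $C(\ell,\epsilon)$ if for all $i\in I$, $y\in Y_i$ and $h\in H_i\setminus\{1\}$, every chain of $\epsilon$-pieces of $Y_i$ from $y$ to $hy$ has at least $\ell$ terms.
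\end{defi}

For subtrees of the Cayley tree of a free group and small $\epsilon$, this is the usual $C(\ell)$ condition. As in that case, it follows from a metric condition. Put
\[
\rho_i=\inf\{|hx-x| : x\in X,\ h\in H_i\setminus\{1\}\}.
\]
If the $Y_i$ are $\theta$-contracting, put $\Pi_i=\sup_{j\neq i}\diam\pi_{Y_i}(Y_j)$. If $X$ is $\delta$-hyperbolic, put
\[
\Delta_i=\sup_{j\neq i}\diam\left(Y_i^{+20\delta}\cap Y_j^{+20\delta}\right).
\]
The diameter of the empty set and the supremum of an empty family are taken to be $0$.

\begin{lemm}
\label{metric criterion}
Let $\ell\in\{6,7\}$ and $\theta,\delta>0$.
\begin{enumerate}
\item If the $Y_i$ are $\theta$-contracting and $\rho_i\geq(\ell-1)\Pi_i+10^5\theta$ for all $i$, then $C(\ell,1000\,\theta)$ holds.
\item If $X$ is $\delta$-hyperbolic, the $Y_i$ are $10\delta$-quasi-convex and $\rho_i\geq(\ell-1)\Delta_i+10^6\delta$ for all $i$, then $C(\ell,5\cdot10^4\delta)$ holds.
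\end{enumerate}
\end{lemm}

\begin{proof}
A point of $Y_i^{+\epsilon}\cap Y_j^{+\epsilon}$ is within $3\epsilon+\theta/10$ of $\pi_{Y_i}(Y_j)$. So in case (i) every $\epsilon$-piece of $Y_i$ has diameter at most $\Pi_i+6\epsilon+\theta$. In case (ii) it has diameter at most $\Delta_i+2\epsilon+20\delta$, by \cite[Prop.~1.2.4]{Cou11}. In both cases the ends of a chain of at most $\ell-1$ pieces are at distance less than $\rho_i$.
\end{proof}

\subsection{Angles}
\label{sec angles}

From here to the end of Section~\ref{sec windmills}, we assume that \emph{the $Y_i$ are $1$-contracting and that $C(\ell,1000)$ holds for some $\ell\geq6$}.

We also enlarge the family. For each point $x\in X$ we add an index, again called $x$, with $Y_x=\{x\}$ and $H_x=\{1\}$. This does not change $N$. The new pieces are contained in balls of radius $1000$, so $C(\ell,1000)$ still holds. We keep the letter $I$ for the enlarged index set.

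\nota We abbreviate $\pi_{Y_i}$ to $\pi_i$, and $\pi_i(Y_j)$ to $\pi_i(j)$.

\begin{defi}
Let $i\in I$ and $j,j'\in I\setminus\{i\}$. The \emph{angle} $\angle_i(j,j')$ is the least $m$ for which there are $j=j_0,\dots,j_m=j'$ in $I\setminus\{i\}$ with $d(\pi_i(j_{r-1}),\pi_i(j_r))\leq900$ for $1\leq r\leq m$. It is infinite if there is no such sequence.
\end{defi}

Angles are $G$-invariant and symmetric, and satisfy the triangle inequality.

\begin{lemm}
\label{rotation angle}
If $h\in H_i\setminus\{1\}$ and $j\neq i$, then $\angle_i(j,hj)\geq\ell$. In particular $h$ fixes no index other than $i$, and $|hx-x|\geq898$ for all $x\in X$.
\end{lemm}

\begin{proof}
Let $j=j_0,\dots,j_m=hj$ be as in the definition. Repeating $j$ if $m=0$, we may assume that $m\geq1$. Since $\pi_i(j_m)=h\pi_i(j_0)$, there is $y\in\pi_i(j_0)$ with $hy\in\pi_i(j_{m-1})^{+901}$. The sets $\pi_i(j_r)^{+901}$, for $0\leq r<m$, form a chain from $y$ to $hy$. By Lemma~\ref{projections}~(iv) each of them lies in a $1000$-piece of $Y_i$. Thus $m\geq\ell$. For the last assertion take $j=x$ and use Lemma~\ref{projections}~(i).
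\end{proof}

\section{Windmills}
\label{sec windmills}

\subsection{Definition}

For $J\subset I$, let $Y_J$ be the union of the $Y_j$, and $N_J$ the subgroup generated by the $H_j$, for $j\in J$.

\begin{defi}[Windmill]
A non-empty subset $J$ of $I$ is a \emph{windmill} if the following hold.
\begin{itemize}
\item[\textup{(W1)}] $J$ is $N_J$-invariant.
\item[\textup{(W2)}] For all $i\notin J$ and $p,p'\in\pi_i(Y_J)$, there are $k,k'\in J$ such that
\[
d(p,\pi_i(k))\leq4,\qquad d(\pi_i(k),\pi_i(k'))<250,\qquad d(\pi_i(k'),p')\leq4.
\]
\item[\textup{(W3)}] $N_J\cap G_i$ is equal to $H_i$ if $i\in J$, and is trivial if $i\notin J$.
\item[\textup{(W4)}] $|gx-x|\geq400$ for all $g\in N_J\setminus\{1\}$ and $x\in X$.
\end{itemize}
Its \emph{boundary} $\partial J$ is the set of $j\notin J$ such that $d(Y_j,Y_J)<100$ or $\diam\pi_j(Y_J)>40$.
\end{defi}

By Lemma~\ref{rotation angle}, every one-element subset of $I$ is a windmill. The boundary of a windmill $J$ is $N_J$-invariant. We first show that adding it to $J$ hardly changes the projections.

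\begin{lemm}
\label{boundary lemma}
Let $J$ be a windmill, $j\in J\cup\partial J$ and $i\notin J$, with $i\neq j$. Then $d(\pi_i(j),\pi_i(Y_J))\leq253$. If $i\notin\partial J$, this distance is at most $102$.
\end{lemm}

\begin{proof}
If $d(Y_j,Y_J)<100$, the distance is at most $102$ by Lemma~\ref{projections}~(i). So assume that $d(Y_j,Y_J)\geq100$. There are then $x,x'\in Y_J$ with projections $q,q'$ on $Y_j$ such that $|q-q'|>40$. Let $p,p'$ be projections of $x,x'$ on $Y_i$. They lie in $P=\pi_i(Y_J)$.

Put $b=250$ if $i\in\partial J$, and $b=40$ otherwise. We suppose that $d(\pi_i(j),P)>b+3$ and derive a contradiction. For each $u\in P$ choose a projection $\hat u$ of $u$ on $Y_j$. We have three estimates.
\begin{itemize}
\item[(a)] \emph{$|q-\hat p|\leq4$ and $|q'-\hat p'|\leq4$.} This is Lemma~\ref{projections}~(v), since $p$ and $p'$ are at distance more than $4$ from $\pi_i(j)$.
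\item[(b)] \emph{If $u,u'\in P$ and $|u-u'|\leq b$, then $|\hat u-\hat u'|\leq1$.} Otherwise $[u,u']$ passes within $1$ of $\hat u$. Then $|u-\hat u|\leq b+1$, and a projection of $\hat u$ on $Y_i$ is a point of $\pi_i(j)$ within $b+3$ of $u$.
\item[(c)] \emph{If $k\in J$ and $u,u'\in\pi_i(k)$, then $|\hat u-\hat u'|\leq12$.} When $|u-u'|\leq2$ this follows from (b). Otherwise $u,u'\in Y_k^{+3}$ by Lemma~\ref{projections}~(iv), so $\hat u$ and $\hat u'$ are within $5$ of $\pi_j(k)$. As $d(Y_j,Y_k)\geq100$, the same item gives $\diam\pi_j(k)\leq2$.
\end{itemize}
If $i\notin\partial J$, then $\diam P\leq40$, and (a) and (b) give $|q-q'|\leq9$. If $i\in\partial J$, then (W2) provides $k,k'\in J$ and points $u_1,u_2\in\pi_i(k)$ and $u_3,u_4\in\pi_i(k')$ such that $|p-u_1|$, $|u_2-u_3|$ and $|u_4-p'|$ are at most $250$. Hence
\[
|q-q'|\leq4+1+12+1+12+1+4=35 .
\]
Both cases contradict $|q-q'|>40$.
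\end{proof}

\begin{coro}
\label{boundary angles}
Let $J$ be a windmill, $i\notin J$ and $j,j'\in(J\cup\partial J)\setminus\{i\}$.
\begin{enumerate}
\item $\angle_i(j,j')\leq3$.
\item If $i\notin\partial J$, then $d(\pi_i(j),\pi_i(j'))<250$.
\end{enumerate}
\end{coro}

\begin{proof}
Choose $p,p'\in\pi_i(Y_J)$ within $254$ of $\pi_i(j)$ and $\pi_i(j')$ respectively. Let $k,k'$ be given by (W2). The sequence $j,k,k',j'$ proves (i). In case (ii) we have $\diam\pi_i(Y_J)\leq40$, so the distance is at most $102+40+102$.
\end{proof}

\subsection{Growing a windmill}
\label{sec growing}

\begin{prop}
\label{growth}
Let $J$ be a windmill and $R$ a set of representatives of $\partial J/N_J$. Put $N'=N_{J\cup\partial J}$ and $J'=N'\cdot(J\cup\partial J)$. Then $J'$ is a windmill,
\[
N_{J'}=N'=N_J*\Big(\freeprod_{j\in R}H_j\Big),
\]
and the natural map $(J\cup\partial J)/N_J\to J'/N'$ is a bijection.
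\end{prop}

The proof occupies this subsection. Let $B$ be the abstract free product of $N_J$ and of the $H_j$, $j\in R$. It maps onto $N'$, and so acts on $X$ and on $I$. We view $B$ as the fundamental group of a star-shaped graph of groups with trivial edge groups, with $N_J$ at the centre and the $H_j$ at the leaves. Let $T$ be its Bass--Serre tree.

The tree $T$ is bipartite. Its \emph{central} vertices are the translates of a vertex $v_0$ with stabilizer $N_J$. Its \emph{peripheral} vertices are the translates of vertices $s_j$, $j\in R$, which are adjacent to $v_0$ and have stabilizer $H_j$. We give each vertex a set of \emph{labels}, by
\[
L(gv_0)=gJ\qquad\text{and}\qquad L(gs_j)=\{gj\}.
\]
This is well defined and $B$-equivariant, and the set of all labels is $J'$. We shall use two facts.
\begin{itemize}
\item By (W3), $N_J$ acts freely on $\partial J$. Hence the neighbours of $v_0$ are labelled bijectively by $\partial J$.
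\item The stabilizer of a peripheral vertex labelled $i$ maps isomorphically onto $H_i$, and acts transitively on the neighbours of that vertex.
\end{itemize}

\voc A \emph{star} is a central vertex together with its neighbours. A vertex $t$ \emph{separates} $v$ from $v'$ if it is peripheral and lies in the interior of the geodesic $[v,v']$ of $T$. Two vertices that are not separated lie in a common star. We put $Y_v=Y_{L(v)}$. If $t$ is a peripheral vertex labelled $i$, we write $\pi_t$ for $\pi_i$.

\begin{lemm}
\label{local angle}
Let $t$ be a vertex labelled $i$ which separates $v$ from $v'$. Assume that $v$ and $v'$ are within $2$ of $t$. For all $j\in L(v)$ and $j'\in L(v')$ we have $j,j'\neq i$ and $\angle_i(j,j')\geq\ell-3$. In particular $d(\pi_t(Y_v),\pi_t(Y_{v'}))\geq900$.
\end{lemm}

\begin{proof}
After a translation, $v$ and $t$ lie in the star of $v_0$. Then $v'$ lies in the star of $hv_0$ for some non-trivial $h$ fixing $t$. Both $j$ and $h^{-1}j'$ belong to $(J\cup\partial J)\setminus\{i\}$. Lemma~\ref{rotation angle} and Corollary~\ref{boundary angles}~(i) give
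\[
\ell\leq\angle_i(h^{-1}j',j')\leq3+\angle_i(j,j').\qedhere
\]
\end{proof}

\begin{lemm}[Separation]
\label{separation}
Let $t$ be a vertex labelled $i$ which separates $v$ from $v'$. Let $p,p'$ be projections on $Y_i$ of points $x\in Y_v$ and $x'\in Y_{v'}$.
\begin{enumerate}
\item $|p-p'|\geq892$ and $|x-x'|\geq890$.
\item There is no $k\neq i$ such that $p$ and $p'$ are both within $800$ of $\pi_i(k)$.
\item If $\ell\geq7$, there are no $k,k'\neq i$ such that $d(p,\pi_i(k))$, $d(\pi_i(k),\pi_i(k'))$ and $d(\pi_i(k'),p')$ are all at most $800$.
\end{enumerate}
\end{lemm}

\begin{proof}
For a peripheral vertex $s\neq v$, let $s[v]$ be the vertex of $[s,v]$ at distance $\min\{2,d_T(s,v)\}$ from $s$. We claim that every projection of $x$ on $Y_s$ is within $4$ of $\pi_s(j)$ for some $j\in L(s[v])$.

We argue by induction on $d_T(s,v)$. If this distance is at most $2$, then $s[v]=v$ and the claim is clear. Otherwise $w=s[v]$ separates $s$ from $v$. By induction, a projection of $x$ on $Y_w$ is within $4$ of $\pi_w(Y_{w[v]})$. By Lemma~\ref{local angle} it is therefore at distance more than $4$ from $\pi_w(Y_s)$. Lemma~\ref{projections}~(v) now proves the claim for $s$.

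Apply the claim at $t$, to $x$ and to $x'$, and use Lemma~\ref{local angle}. We obtain $j,j'\neq i$ with
\[
d(p,\pi_i(j))\leq4,\qquad d(p',\pi_i(j'))\leq4,\qquad\angle_i(j,j')\geq\ell-3 .
\]
Since the angle exceeds $1$, we have $|p-p'|\geq892$, and (i) follows from Lemma~\ref{projections}~(i). An index as in (ii) would give $\angle_i(j,j')\leq2$. Indices as in (iii) would give $\angle_i(j,j')\leq3$.
\end{proof}

\begin{coro}
\label{labels}
Distinct vertices of $T$ have no label in common.
\end{coro}

\begin{proof}
This is true for two vertices of a star. If $v$ and $v'$ are separated, then $Y_v$ and $Y_{v'}$ are disjoint.
\end{proof}

\begin{lemm}
\label{loxodromic}
If $g\in B$ fixes no vertex of $T$, then $|gx-x|\geq400$ for all $x\in X$, and $g$ fixes no element of $I$.
\end{lemm}

\begin{proof}
Let $(t_r)_{r\in\mathbf Z}$ be the consecutive peripheral vertices on the axis of $g$, numbered so that $gt_r=t_{r+m}$ with $m\geq1$. Put
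\[
F_r^+=\pi_{t_r}(Y_{t_{r+1}})\qquad\text{and}\qquad F_r^-=\pi_{t_r}(Y_{t_{r-1}}).
\]
By Lemma~\ref{local angle}, $d(F_r^+,F_r^-)\geq900$. Say that a point $x$ is \emph{ahead of} $r$ if all its projections on $Y_{t_r}$ are within $4$ of $F_r^+$, and \emph{behind} $r$ if they are all within $4$ of $F_r^-$. These properties exclude each other. By Lemma~\ref{projections}~(v), a point that is not ahead of $r$ is behind $r+1$. Hence the set $E(x)$ of integers $r$ such that $x$ is ahead of $r$ is an initial segment of $\mathbf Z$.

Suppose that $x$ is ahead of $r+1$ and let $y\in Y_{t_r}$. Projections $p,p'$ of $x,y$ on $Y_{t_{r+1}}$ satisfy $|p-p'|\geq896$. Thus $[x,y]$ passes within $1$ of $p'$, and Lemma~\ref{projections}~(ii) gives $|x-y|\geq|x-p'|-1\geq|x-p|+893$. Therefore
\[
d(x,Y_{t_r})\geq d(x,Y_{t_{r+1}})+893 .
\]
It follows that $x$ is not ahead of every integer. By symmetry it is not behind every integer, so $E(x)\neq\emptyset$. Let $r$ be the largest element of $E(x)$. Then $x$ is behind $r+2$. The point $g^2x$ is ahead of $r+2m$, hence of $r+2$. By Lemma~\ref{projections}~(i) we get $|g^2x-x|\geq890$, so $|gx-x|\geq445$.

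Now suppose that $g$ fixes $i\in I$. By Corollary~\ref{labels}, $i$ is not a label. Take $x\in Y_i$ in the argument above. As $g^2x\in Y_i$, the set $\pi_{t_{r+2}}(i)$ is within $4$ of both $F_{r+2}^+$ and $F_{r+2}^-$. So the labels of $t_{r+1}$ and $t_{r+3}$ make an angle at most $2$ at the label of $t_{r+2}$. This contradicts Lemma~\ref{local angle}.
\end{proof}

\paragraph{End of the proof of Proposition \ref{growth}.}
An element of the kernel of $B\to N'$ fixes every index. By Lemma~\ref{loxodromic} it fixes a vertex of $T$. Since the vertex groups embed in $G$, it is trivial. So we identify $B$ with $N'$. For $i\in J'$ the group $H_i$ lies in $N'$. Hence $N_{J'}=N'$, and (W1) holds for $J'$.

An element of $N'$ that fixes a vertex is conjugate in $N'$ to an element of $N_J$, or of $H_j$ with $j\in R$. Thus (W3) and (W4) for $J'$ follow from the same properties for $J$, together with Lemmas~\ref{rotation angle} and~\ref{loxodromic}.

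Next we prove (W2). Let $i\notin J'$ and let $p,p'$ be projections on $Y_i$ of points $x\in Y_v$ and $x'\in Y_{v'}$. Let $t_1,\dots,t_m$ be the vertices separating $v$ from $v'$, in order, and put $t_0=v$ and $t_{m+1}=v'$. Consider the statements
\begin{align*}
(A_r)&\qquad d(p,\pi_i(k))\leq4\ \text{ for some } k\in L(t_r),\\
(A'_r)&\qquad d(p',\pi_i(k'))\leq4\ \text{ for some } k'\in L(t_r).
\end{align*}
Clearly $(A_0)$ and $(A'_{m+1})$ hold. Let $1\leq r\leq m$. If $(A_r)$ and $(A'_r)$ both failed, then by Lemma~\ref{projections}~(v) the projections of $x$ and $x'$ on $Y_{t_r}$ would be within $4$ of $\pi_{t_r}(i)$. Lemma~\ref{separation}~(ii) forbids this. Consequently, if $r\leq m$ is the largest integer such that $(A_r)$ holds, then $(A'_{r+1})$ holds. The vertices $t_r$ and $t_{r+1}$ lie in the star of some $gv_0$. The corresponding labels $k,k'$ belong to $g(J\cup\partial J)$, and $i$ does not. Corollary~\ref{boundary angles}~(ii) gives $d(\pi_i(k),\pi_i(k'))<250$, as required.

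Finally, the map between orbit spaces is onto by construction. Suppose that $j$ and $gj$ both lie in $J\cup\partial J$, with $g\in N'$. They are labels of vertices $v,v'$ of the star of $v_0$, and $gv=v'$ by Corollary~\ref{labels}. If $v=v_0$, then $g\in N_J$. Otherwise $v$ and $v'$ are $N_J$-translates of the same vertex $s_k$. In both cases $j$ and $gj$ lie in the same $N_J$-orbit. \qed

\subsection{Exhaustion by windmills}
\label{sec exhaustion}

Fix any $o\in I$. Put $J_0=\{o\}$, and let $J_{n+1}=J_n'$ be given by Proposition~\ref{growth}. We write $N_n=N_{J_n}$ and $W_n=Y_{J_n}$. We denote by $T_n$ the tree associated with $J_n$. Its set of labels is $J_{n+1}$.

\begin{prop}
\label{exhaustion}
The following hold.
\begin{enumerate}
\item $N$ is the free product of the $H_i$ over a set of representatives of $I/N$.
\item $N\cap G_i=H_i$ for all $i\in I$.
\item $|gx-x|\geq400$ for all $g\in N\setminus\{1\}$ and $x\in X$.
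\item For all $n$, the sets $\partial J_n$ and $N\cdot J_n$ are disjoint.
\end{enumerate}
\end{prop}

\begin{proof}
Since points are indices, $W_{n+1}$ contains all points at distance less than $100$ from $W_n$. As $X$ is geodesic, the $W_n$ exhaust $X$. Each $Y_i$ therefore meets some $W_n$, and then $i\in J_{n+1}$. So $I$ and $N$ are the increasing unions of the $J_n$ and of the $N_n$. Items (ii) and (iii) follow from (W3) and (W4).

By the last assertion of Proposition~\ref{growth} and induction, two elements of $J_n\cup\partial J_n$ in the same $N$-orbit are in the same $N_n$-orbit. This gives (iv). It also shows that $o$, together with representatives of all the sets $\partial J_n/N_n$, forms a set of representatives of $I/N$. The successive free product decompositions give (i) for this set.
\end{proof}

\subsection{Windmills in a hyperbolic space}
\label{sec bigons}

In this subsection we assume in addition that \emph{$X$ is $\delta$-hyperbolic with $\delta=1/50$, that the $Y_i$ are $10\delta$-quasi-convex, and that $\ell\geq7$}.

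Let $\Gamma$ be the graph with vertex set $I$ in which distinct indices $i,j$ are adjacent when $d(Y_i,Y_j)<100$. It is connected. Let $\bar\Gamma$ be the graph with vertex set $I/N$ in which distinct orbits are adjacent when they have adjacent representatives. The image of $i$ in $\bar\Gamma$ is denoted by $\bar\imath$.

\begin{theo}
\label{graph hyperbolic}
The graph $\bar\Gamma$ is hyperbolic, with a universal constant.
\end{theo}

We shall show that its geodesic bigons are thin, by following two geodesics down through the windmills of Subsection~\ref{sec exhaustion}. The first lemma relates these windmills to the balls of $\bar\Gamma$.

\begin{lemm}
\label{windmill qc}
For all $n$, the set $W_n$ is $2$-quasi-convex, and $\partial J_n$ is the set of vertices of $\Gamma$ outside $J_n$ that have a neighbour in $J_n$.
\end{lemm}

\begin{proof}
The first assertion implies the second. Indeed, if $\diam\pi_j(W_n)>40$, then a geodesic with endpoints in $W_n$ passes within $1$ of $Y_j$, so $d(Y_j,W_n)\leq3$.

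The first assertion is true for $n=0$. Assume it for $n$. By thinness of quadrilaterals, the set $U=\{x : d(x,W_n)<100\}$ is $8\delta$-quasi-convex. The set $V=Y_{J_n\cup\partial J_n}$ contains $U$, and is a union of $10\delta$-quasi-convex sets meeting $U$. So $V$ is $18\delta$-quasi-convex.

Let $x,x'\in W_{n+1}$, say $x\in Y_v$ and $x'\in Y_{v'}$ with $v,v'$ in $T_n$. Let $t_1,\dots,t_m$ be the vertices separating $t_0=v$ from $t_{m+1}=v'$, in order. By Lemma~\ref{separation}~(i) and contraction, a geodesic $[x,x']$ contains points $x=c_0,c_1,\dots,c_{m+1}=x'$ such that $c_r$ is within $1$ of a point of $Y_{t_r}$. Whatever their order, the subsegments $[c_r,c_{r+1}]$ cover $[x,x']$. Since $t_r$ and $t_{r+1}$ lie in a common star, $c_r$ and $c_{r+1}$ are within $1$ of the same translate $gV\subset W_{n+1}$. Hence $[c_r,c_{r+1}]$ lies in the $(1+8\delta)$-neighbourhood of $gV$.
\end{proof}

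The \emph{level} of $i$, or of $\bar\imath$, is the distance from $\bar o$ to $\bar\imath$ in $\bar\Gamma$. By Lemma~\ref{windmill qc} and induction, $N\cdot J_n$ is the set of indices of level at most $n$. By Proposition~\ref{exhaustion}~(iv), the elements of $\partial J_n$ have level $n+1$. Since $J_{n+1}$ is $N_{n+1}$-invariant and contains $J_n\cup\partial J_n$, we also have
\begin{equation}
\label{far}
d(Y_i,N_{n+1}W_n)\geq100\qquad\text{for all } i\notin J_{n+1}.
\end{equation}

\begin{lemm}[Lifting]
\label{lifting}
Let $i\in\partial J_n$. Every neighbour of $\bar\imath$ of level at most $n+1$ has a preimage in $J_n\cup\partial J_n$ which is adjacent to $i$.
\end{lemm}

\begin{proof}
Choose a preimage $k$ adjacent to $i$. It lies in $J_{n+1}\cup\partial J_{n+1}$, and its level forces $k\in J_{n+1}$. So $i$ and $k$ are labels of vertices of $T_n$. By Lemma~\ref{separation}~(i) these vertices are not separated, hence lie in a common star. The centre of that star and $v_0$ are both neighbours of the vertex labelled $i$. Thus some $h\in H_i$ sends the centre to $v_0$, and $hk$ is the required preimage.
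\end{proof}

\begin{defi}
An \emph{$n$-pair} is a pair $(i,i')$ of elements of $\partial J_n$, possibly equal, for which there is a point $z\in X$ such that
\[
d(z,Y_i)<150,\qquad d(z,Y_{i'})<150,
\]
and, if $n\geq1$, such that $d(z,N_nW_{n-1})\geq100$.
\end{defi}

The set of $n$-pairs is $N_n$-invariant. The members of an $n$-pair are at distance at most $3$ in $\Gamma$: take a geodesic of length less than $300$ from $Y_i$ to $Y_{i'}$ and cut it into three equal parts.

\begin{lemm}[Descent]
\label{descent}
Let $(i,i')$ be an $(n+1)$-pair. Let $k,k'\in J_{n+1}$ be neighbours of $i$ and $i'$ respectively. Then $(gk,gk')$ is an $n$-pair for some $g\in N_{n+1}$.
\end{lemm}

\begin{proof}
Let $z$ be a point as in the definition. By (\ref{far}), $k$ and $k'$ are not in $N_{n+1}J_n$. So they are labels of peripheral vertices of $T_n$.

Suppose that a vertex $t$ separates these two vertices. Its label lies in $J_{n+1}$, hence differs from $i$ and $i'$. By Lemma~\ref{projections}~(i), some point of $Y_k$ projects on $Y_t$ within $102$ of $\pi_t(i)$, and some point of $Y_{k'}$ projects within $102$ of $\pi_t(i')$. For the same reason $d(\pi_t(i),\pi_t(i'))\leq302$. This contradicts Lemma~\ref{separation}~(iii), and is the only place where $\ell\geq7$ is used. The two vertices therefore lie in a common star. After translating all the data by an element of $N_{n+1}$, we have $k,k'\in\partial J_n$.

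For each $u\in X$ choose a projection $\hat u$ of $u$ on $W_n$. By Lemma~\ref{hyperbolic projections} with $\alpha=2$,
\begin{equation}
\label{passes}
\text{if } |\hat u-\hat w|>5, \text{ then } [u,w] \text{ passes within $3$ of $\hat u$ and of $\hat w$.}
\end{equation}
We show in three steps that $d(\hat z,Y_k)\leq124$. Choose $a,x\in Y_i$ and $y,b\in Y_k$ such that
\[
|z-a|<150,\qquad|x-y|<100,\qquad d(b,W_n)<100 .
\]
\begin{itemize}
\item The point $z$ and the set $Y_i$ are at distance at least $100$ from $W_n$. So the geodesics $[z,a]$ and $[a,x]$ stay at distance at least $25$ from $W_n$. By (\ref{passes}), $|\hat z-\hat x|\leq10$.
\item If $|\hat x-\hat y|>5$, then $|x-\hat y|\leq103$ by (\ref{passes}). On the other hand Lemma~\ref{hyperbolic projections}~(i) gives $|x-\hat y|\geq100+|\hat x-\hat y|-5$. In all cases $|\hat x-\hat y|\leq8$.
\item Either $|\hat y-\hat b|\leq5$, and then $|\hat y-b|\leq106$, or $[y,b]$ passes within $3$ of $\hat y$. In both cases $d(\hat y,Y_k)\leq106$.
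\end{itemize}
In the same way $d(\hat z,Y_{k'})\leq124$.

Let $z'$ be the point of $[z,\hat z]$ at distance $1$ from $\hat z$. It is within $125$ of $Y_k$ and of $Y_{k'}$. Since $|z-z'|<d(z,W_n)$, it does not lie in $W_n$. So the index $z'$ is not in $J_n$. If $n\geq1$, then (\ref{far}) gives $d(z',N_nW_{n-1})\geq100$. Hence $(k,k')$ is an $n$-pair.
\end{proof}

\begin{coro}
\label{fellow travel}
Let $(a_0,\dots,a_m)$ and $(b_0,\dots,b_m)$ be the vertices of two geodesics of $\bar\Gamma$. Assume that $a_0=b_0$, and that $a_m$ and $b_m$ are equal or adjacent. Then $d(a_n,b_n)\leq3$ for all $n$.
\end{coro}

\begin{proof}
We may assume that $m\geq1$. Build the windmills from a preimage $o$ of $a_0$. Having level $m$, the vertex $a_m$ has a preimage $i\in\partial J_{m-1}$. By Lemma~\ref{lifting}, $b_m$ has a preimage $i'\in\partial J_{m-1}$ equal or adjacent to $i$. Take $z\in Y_i$ with $d(z,Y_{i'})<100$. In view of (\ref{far}), this point shows that $(i,i')$ is an $(m-1)$-pair.

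Suppose that $n\geq1$ and that some $n$-pair lies over $(a_{n+1},b_{n+1})$. By Lemma~\ref{lifting}, its members have neighbours in $J_n$ lying over $a_n$ and $b_n$. Lemma~\ref{descent} then gives an $(n-1)$-pair over $(a_n,b_n)$. By descending induction, $d(a_n,b_n)\leq3$ for all $n\geq1$.
\end{proof}

\paragraph{End of the proof of Theorem \ref{graph hyperbolic}.}
Consider two geodesics of $\bar\Gamma$ from a common vertex to equal or adjacent vertices. If their lengths differ, extend the shorter one by an edge to the end of the other. Corollary~\ref{fellow travel} shows that the vertex sets of the two original geodesics are at Hausdorff distance at most $3$.

Now consider a geodesic bigon of length at least $1$, whose endpoints may lie inside edges. The first vertices of its two sides are equal or adjacent, and so are the last ones. Compare both sides with a geodesic from the first vertex of one side to the last vertex of the other. We find that each side lies in the $7$-neighbourhood of the other.

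We conclude with P.~Papasoglu's criterion \cite[Th.~1.4]{Pap95}: \emph{a connected graph in which all geodesic bigons are $K$-thin is hyperbolic, with a constant depending only on $K$}. It is stated in \cite{Pap95} for Cayley graphs; for arbitrary graphs see \cite[Th.~2.2 and Rem.~2.3]{Kap02} or \cite[Prop.~3.1]{AJW}. The latter paper applies it to cubical small cancellation. \qed

\section{Small cancellation theory}
\label{sec main}

We return to an arbitrary rotation family $(Y_i,H_i)_{i\in I}$. The metric is no longer normalized, and $I$ is the original index set.

\subsection{The cone-off}

Fix $r_0>0$. The cone $C(Y_i)$ is $Y_i\times[0,r_0]$ with $Y_i\times\{0\}$ collapsed to a point, its apex. The cone-off $\dot X$ is obtained by gluing every $C(Y_i)$ to $X$ along $Y_i\times\{r_0\}$. The group $G$ acts on $\dot X$, and $\bar G$ acts on $\bar X=\dot X/N$. Topological statements about $\bar X$ refer to the quotient topology.

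For metric statements we use the construction of \cite[\S2.1, \S3.1 and \S3.6]{Cou11}. Each cone carries a metric in which the radii are geodesics of length $r_0$. The distance $|u-u'|_{\dot X}$ is the infimum of the lengths of the finite sequences from $u$ to $u'$ in which consecutive points lie both in $X$ or both in one cone. We need only the following properties, which come from \cite[\S2.1 and \S3.1]{Cou11}.
\begin{itemize}
\item[(M1)] For all $x,x'\in X$,
\[
\min\Big\{2r_0,\ \frac{2r_0}{\pi\sinh r_0}|x-x'|\Big\}\leq|x-x'|_{\dot X}\leq|x-x'| .
\]
\item[(M2)] Distinct apices are at distance at least $2r_0$. Away from the apices, the radial projection onto $X$ is continuous.
\end{itemize}
We endow $\dot X$ with the associated length metric $d_{\dot X}$, and $\bar X$ with the quotient pseudo-metric. As in \cite{Cou11}, an action is \emph{proper} if every point is the centre of a ball $U$ such that $gU\cap U\neq\emptyset$ for only finitely many $g$.

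\begin{lemm}
\label{cone-off graph}
Let $D>0$. Let $\Gamma$ be the graph with vertex set $I\sqcup X$ in which distinct $i,j$ are adjacent when $d(Y_i,Y_j)<D$, where $Y_x=\{x\}$. There is a $G$-equivariant quasi-isometry $f$ from $\dot X$ to $\Gamma$.
\end{lemm}

\begin{proof}
Put $f(u)=u$ if $u\in X$, and $f(u)=i$ if $u\in C(Y_i)\setminus X$. Every vertex is in the image of $f$. Since the cones have diameter at most $2r_0$,
\[
d_{\dot X}(u,u')\leq(2r_0+D)\big(d_\Gamma(f(u),f(u'))+1\big).
\]
Conversely, suppose that $d_{\dot X}(u,u')<r_0$ and $f(u)\neq f(u')$. A sequence of length less than $r_0$ from $u$ to $u'$ contains points $x\in Y_{f(u)}$ and $x'\in Y_{f(u')}$. By (M1), $|x-x'|\leq\pi\sinh r_0$. Hence $d_\Gamma(f(u),f(u'))\leq3+\pi\sinh (r_0)/D$. Since $d_{\dot X}$ is a length metric, subdividing paths gives an affine upper bound for all $u,u'$.
\end{proof}

\subsection{Statement of the theorems}

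A space is \emph{weakly contractible} if it is path-connected and all its homotopy groups vanish.

\begin{theo}[$C(6)$ theorem]
\label{C6 theorem}
Let $G$ act by isometries on a geodesic space $X$, and let $\theta>0$. Let $(Y_i,H_i)_{i\in I}$ be a rotation family satisfying $C(6,1000\,\theta)$ in which every $Y_i$ is $\theta$-contracting.
\begin{enumerate}
\item There is a set $R$ of representatives of $I/N$ such that $N=\freeprod_{i\in R}H_i$.
\item Every group $G_i/H_i$ embeds in $\bar G$. Every non-trivial element of $N$ moves every point of $X$ by at least $400\,\theta$.
\item If $X$ is simply connected and the $Y_i$ are path-connected, then $\bar X$ is simply connected.
\item If $X$ and the $Y_i$ are weakly contractible, then so is $\bar X$.
\end{enumerate}
\end{theo}

\rem In (iv), Whitehead's theorem shows that $\bar X$ is contractible as soon as it has the homotopy type of a CW-complex. This is the case if $X$ is a simplicial complex, the action is simplicial and the $Y_i$ are subcomplexes.

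\begin{theo}[$C(7)$ theorem]
\label{C7 theorem}
Let $G$ act by isometries on a geodesic $\delta$-hyperbolic space $X$, with $\delta>0$. Let $(Y_i,H_i)_{i\in I}$ be a rotation family satisfying $C(7,5\cdot10^4\delta)$ in which every $Y_i$ is $10\delta$-quasi-convex. The conclusions of Theorem~\ref{C6 theorem} hold with $\theta=50\delta$. Moreover:
\begin{enumerate}
\item For every $r_0>0$, the space $\bar X$ is a hyperbolic length space.
\item If $G$ acts properly on $X$ and every $H_i$ has finite index in $G_i$, then $\bar G$ acts properly by isometries on $\bar X$.
\item If $G$ acts properly and co-compactly on $X$, every $H_i$ acts co-compactly on $Y_i$ and $I/G$ is finite, then $\bar X/\bar G$ is compact and $\bar G$ is hyperbolic.
\end{enumerate}
\end{theo}

Together with Corollary~\ref{qc contracting} and Lemma~\ref{metric criterion}, these theorems give the metric statement of the introduction.

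\begin{coro}
\label{metric theorem}
Let $X$ be geodesic and $\delta$-hyperbolic, with $\delta>0$. Let $(Y_i,H_i)_{i\in I}$ be a rotation family of $10\delta$-quasi-convex subsets.
\begin{enumerate}
\item If $\rho_i\geq5\Delta_i+10^6\delta$ for all $i$, the conclusions of Theorem~\ref{C6 theorem} hold with $\theta=50\delta$.
\item If $\rho_i\geq6\Delta_i+10^6\delta$ for all $i$, the conclusions of Theorem~\ref{C7 theorem} hold.
\end{enumerate}
\end{coro}

\rem The strongly quasi-convex sets of \cite{Cou11} are path-connected and $10\delta$-quasi-convex. So the corollary applies under the hypotheses of \cite[Th.~4.2.2]{Cou11}, for any positive $\delta_0,\Delta_0$ with $6\Delta_0+10^6\delta_0\leq1$. The case $\delta=0$ is included. Indeed we then have $\rho>6\Delta$, and replacing $0$ by a small $\delta>0$ increases $\Delta$ by at most $40\delta$.

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{C6 theorem}]
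Rescale $X$ so that $\theta=1$, and enlarge the family as in Subsection~\ref{sec angles}. The added indices have trivial groups. So (i) and (ii) follow from Proposition~\ref{exhaustion}.

Since $N\cap G_i=H_i$, the space $\bar X$ is obtained from $X/N$ by attaching a cone along each map $Y_i/H_i\to X/N$, for $i\in R$. By (ii), the projections $X\to X/N$ and $Y_i\to Y_i/H_i$ are regular coverings.

Under the assumptions of (iii), $\pi_1(X/N)=N$, and the image of $\pi_1(Y_i/H_i)$ in this group is conjugate to $H_i$. By (i) and van Kampen's theorem, $\bar X$ is simply connected.

Under the assumptions of (iv), the spaces $X/N$ and $Y_i/H_i$ are aspherical. Their singular homology is thus naturally that of the groups $N$ and $H_i$. In positive degrees, the homology of a free product is the direct sum of the homologies of its factors. Hence (i) shows that
\[
\bigoplus_{i\in R}\mathrm H_n(Y_i/H_i)\longrightarrow\mathrm H_n(X/N)
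\]
is an isomorphism for all $n\geq1$. Cover $\bar X$ by the union of the open cones and the complement of the apices. The Mayer--Vietoris sequence gives $\mathrm H_n(\bar X)=0$ for all $n\geq2$. Since $\bar X$ is simply connected, the Hurewicz theorem proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C7 theorem}]
By Corollary~\ref{qc contracting}, Theorem~\ref{C6 theorem} applies with $\theta=50\delta$. Its item (ii) and (M2) show that every point of $\dot X$ is isolated in its $N$-orbit. As $N$ acts by isometries, each orbit is uniformly discrete, hence closed. So the pseudo-metric of $\bar X$ is a metric. Being the quotient of a length metric, it is a length metric.

Apply Lemma~\ref{cone-off graph} with $D=100\,\theta$. After rescaling, $\Gamma$ is the graph of Subsection~\ref{sec bigons}. The equivariant map $f$ induces a quasi-isometry from $\bar X$ to $\bar\Gamma$, which is hyperbolic by Theorem~\ref{graph hyperbolic}. Hyperbolicity is a quasi-isometry invariant of length spaces \cite{Vai05}. This proves (i).

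Let $U$ be an open ball centred at $u\in\dot X$, and $\bar U$ its image in $\bar X$. The set of $\bar g\in\bar G$ with $\bar g\bar U\cap\bar U\neq\emptyset$ is the image of the set $E$ of $g\in G$ with $gU\cap U\neq\emptyset$. Assume that $G$ acts properly on $X$, and take $U$ small. By (M2), the set $E$ is finite if $u$ is not an apex, and $E=G_i$ if $u$ is the apex of $C(Y_i)$. This proves (ii).

Under the assumptions of (iii), $\bar X/\bar G$ is covered by the images of a compact subset of $X$ and of finitely many cones over compact sets. So it is compact. Moreover the images of the $Y_i$ in $X/N$ have diameter bounded by some number $K$. For $\bar x,\bar x'\in X/N$ we therefore have
\[
d_{X/N}(\bar x,\bar x')\leq(K+D)\big(d_{\bar\Gamma}(\bar x,\bar x')+1\big)
\quad\text{and}\quad
d_{\bar\Gamma}(\bar x,\bar x')\leq\frac{d_{X/N}(\bar x,\bar x')}{D}+1 .
\]
Every vertex of $\bar\Gamma$ is within $1$ of a point of $X/N$. Thus the length space $X/N$ is quasi-isometric to $\bar\Gamma$, and is hyperbolic. The group $\bar G$ acts on it properly and co-compactly. By the \v{S}varc--Milnor lemma, $\bar G$ is hyperbolic.
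\end{proof}

\section{Examples}
\label{sec examples}

We first apply the theorems to totally geodesic submanifolds. The next statement covers the pairs of real, complex and quaternionic hyperbolic spaces considered in \cite[\S5]{Cou11}. Its first item also allows manifolds that contain flats.

\begin{theosec}
\label{manifolds}
Let $X$ be a complete simply connected manifold of non-positive curvature, and $G$ a discrete torsion-free group of isometries of $X$. Let $Y$ be a complete connected totally geodesic submanifold, with stabilizer $H$ in $G$. Let $\rho$, $\Pi$ and $\Delta$ be the constants of the rotation family $(gY,gHg^{-1})_{g\in G/H}$. Let $\bar P$ be the space obtained by attaching a cone to $X/G$ along the map $Y/H\to X/G$.
\begin{enumerate}
\item If $Y$ is $\theta$-contracting and $\rho\geq5\Pi+10^5\theta$, then $\bar P$ is a classifying space for $\bar G=G/\langle\!\langle H\rangle\!\rangle$.
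\item The same holds if $X$ is $\delta$-hyperbolic, with $\delta>0$, and $\rho\geq5\Delta+10^6\delta$.
\item If moreover $\rho\geq6\Delta+10^6\delta$, and $X/G$ and $Y/H$ are compact, then $\bar G$ is hyperbolic.
\end{enumerate}
\end{theosec}

\begin{proof}
The set $Y$ is convex, and both $X$ and $Y$ are contractible. By Lemma~\ref{metric criterion} and Corollary~\ref{qc contracting}, Theorem~\ref{C6 theorem} applies in cases (i) and (ii). The space $\bar X$ is obtained by attaching cones over manifolds to a manifold, so it has the homotopy type of a CW-complex. Hence it is contractible.

The map $X/N\to X/G$ is a regular covering with group $\bar G$. Since $H\subset N$, its pull-back to $Y/H$ is trivial. It therefore extends over the cones to a regular covering $\bar X\to\bar P$ with the same group. This proves (i) and (ii). Item (iii) follows from Corollary~\ref{metric theorem}.
\end{proof}

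If the curvature is at most $-1$, one can take $\delta=\ln3$. Since the nearest point projection on $Y$ is $1$-Lipschitz and $H$-equivariant, $\rho$ is the systole of $Y/H$. This gives the first theorem of the introduction.

\paragraph{}
Optimality comes from two classical examples.

\begin{propsec}
\label{optimal}
For $\ell\in\{5,6\}$ there are a free co-compact action of a group $G$ on a simplicial tree $X$, and a rotation family of lines with $H_i=G_i$ and $I/G$ finite, with the following properties.
\begin{enumerate}
\item If $X$ is viewed as a $\delta$-hyperbolic space with $0\leq\delta<1/40$, then $\rho_i=\ell$ and $\Delta_i=1+40\delta$ for all $i$.
\item The family satisfies $C(\ell,\epsilon)$ for all sufficiently small $\epsilon$.
\item If $\ell=5$, then $\bar X$ is a $2$-sphere. If $\ell=6$, then $\bar G=\mathbf Z^2$ and $\bar X$ is not hyperbolic.
\end{enumerate}
\end{propsec}

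\begin{proof}
Let $\Sigma$ be the boundary of the dodecahedron if $\ell=5$, and the hexagonal tiling of the plane if $\ell=6$. Let $\Theta$ be its $1$-skeleton, with edges of length $1$, and $X$ the universal cover of $\Theta$. For $\ell=5$ let $G=\pi_1(\Theta)$. For $\ell=6$ let $G$ be the group of lifts to $X$ of the translations of the tiling. Let the $Y_i$ be the lines of $X$ that cover boundaries of faces, and $H_i$ their stabilizers. No non-trivial translation of the plane preserves a hexagon. So in both cases $H_i$ is generated by an element of $\pi_1(\Theta)$ of translation length $\ell$.

A reduced path of length $2$ in $\Theta$ lies in the boundary of exactly one face. Since $\Theta$ is trivalent, two distinct lines are disjoint or share exactly one edge. This gives (i). It also shows that $\epsilon$-pieces have diameter at most $1+2\epsilon$ for $\epsilon<1/2$, which gives (ii). Finally $\Sigma$ is simply connected, so $N=\pi_1(\Theta)$ and $\bar X=\Sigma$. For $\ell=6$, the group $\bar G$ is the group of translations of the tiling, and $\bar X$ is quasi-isometric to the Euclidean plane.
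\end{proof}

Letting $\delta$ tend to $0$, we see that the coefficients $5$ and $6$ in Corollary~\ref{metric theorem} cannot be lowered, even if $10^6$ is replaced by a larger number. Likewise $C(6)$ cannot be replaced by $C(5)$ in Theorem~\ref{C6 theorem}, nor $C(7)$ by $C(6)$ in Theorem~\ref{C7 theorem}. With $\delta=0$, the second example shows that \cite[Th.~4.2.2]{Cou11} fails for $\Delta_0=1/6$, whatever $\delta_0$.

\end{document}
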